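\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Base}{\mathrm{Base}}
\newcommand{\NS}{\mathrm{NS}_{\mathbb{R}}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Hull}{\mathcal{H}}

\title{Regularising finitely generated subgroups of the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A group of birational transformations of the plane is regularisable if it is conjugate to a group of automorphisms of a projective surface. We prove that, over an algebraically closed field of any characteristic, a finitely generated subgroup of the plane Cremona group is regularisable as soon as each of its elements is. This answers a question of Lonjou and Urech. Equivalently, a finitely generated subgroup either fixes a vertex of the blow-up median graph or contains an element with positive translation length in this graph.
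\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field. Given a birational transformation $f \in \Bir(\PP^2_k)$, let $b(f)$ denote the number of its base-points, infinitely near points included. The \emph{dynamical number of base-points} of $f$ is the limit
$$\mu(f):= \lim\limits_{n \to + \infty} \frac{b(f^n)}{n}.$$
This conjugacy invariant was introduced in \cite{BD}. It vanishes exactly when $f$ is \emph{regularisable}, i.e.\ conjugate by a birational map to an automorphism of a smooth projective surface \cite{BD,LU}. Similarly, a subgroup of $\Bir(\PP^2_k)$ is \emph{regularisable} if a single birational map conjugates it into the automorphism group of a smooth projective surface.

\medskip \noindent
These notions have a geometric meaning. Lonjou and Urech \cite{LU} showed that $\Bir(\PP^2_k)$ acts on a median graph, the \emph{blow-up graph}, whose vertices are marked rational surfaces and whose edges are blow-ups of points. The translation length of $f$ in this graph is $2\mu(f)$. A subgroup is regularisable if and only if it fixes a vertex, if and only if $b$ is bounded on it. This leads to the following problem, raised in \cite{LU}; see also \cite{GLU} and the survey \cite{Survey}.

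\begin{question}\label{question}
Let $G \leq \Bir(\PP^2_k)$ be a finitely generated subgroup all of whose elements are regularisable. Is $G$ regularisable?
\end{question}

\noindent
Finite generation is necessary. The maps $(x,y) \mapsto (x+P(y),y)$, $P \in k[y]$, are all regularisable, but $b$ is unbounded on the group they form. Also, median geometry alone cannot give the answer. A finitely generated group acting on a median graph with only elliptic elements has bounded orbits if the graph has finite cubical dimension \cite{Sageev}, or more generally if it has no infinite cube \cite{GLU}. But the blow-up graph contains infinite cubes, and on such graphs even finitely generated torsion groups may have unbounded orbits \cite{Osajda}.

\medskip \noindent
Two cases have been treated before. Over finite fields, Genevois, Lonjou and Urech \cite{GLU} deduced a regularisation theorem from their fixed-point theorem. Over an arbitrary field, Lonjou, Przytycki and Urech \cite{LPU} answered a question of Favre \cite{Favre} by proving that a finitely generated group has bounded degree if each of its cyclic subgroups does. Such a group is regularisable, and the case of groups without elements of exponential degree growth follows easily. To our knowledge, Question~\ref{question} remained open for all the other groups, in particular for non-elementary subgroups of $\Bir(\PP^2_{\mathbb{C}})$. Our main result answers it in general.

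\begin{thm}\label{thm:Main}
Let $k$ be an algebraically closed field and $G \leq \Bir(\PP^2_k)$ a finitely generated subgroup. If every element of $G$ is regularisable, then $G$ is regularisable.
\end{thm}

\noindent
The statement extends to perfect fields, see Remark~\ref{rem:Perfect}. In terms of the blow-up graph, it reads as follows.

\begin{cor}\label{cor:Median}
A finitely generated subgroup of $\Bir(\PP^2_k)$ either fixes a vertex of the blow-up graph or contains an element $f$ with $\mu(f)>0$.
\end{cor}

\noindent
Recall that the \emph{dynamical degree} $\lambda(f):= \lim \deg(f^n)^{1/n}$ is either $1$, a Salem number, or a Pisot number \cite{DF}. Blanc and Cantat \cite{BC} proved that $f$ is regularisable when $\lambda(f)$ is a Salem number. Theorem~\ref{thm:Main} extends this criterion from elements to groups.

\begin{cor}\label{cor:Salem}
Let $G \leq \Bir(\PP^2_k)$ be a finitely generated subgroup. Assume that no element of $G$ has linear degree growth, and that $\lambda(f)$ is $1$ or a Salem number for every $f \in G$. Then $G$ is regularisable.
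\end{cor}

\noindent
Our strategy has a parallel in Genevois's work on translation lengths in crossing and contact graphs \cite{Genevois}. There, the graphs of interest are not locally finite, and one discards all the hyperplanes except those in contact with the convex hull of an axis. The fact that the isometry is loxodromic in a hyperbolic model forces what remains to be locally finite, after which a pigeonhole argument applies. Axes are detected through skewered hyperplanes. We cannot quote the theorems of \cite{Genevois}, because a vertex of the blow-up graph has infinitely many neighbours, but we also aim at local finiteness, with the Picard--Manin space as our hyperbolic model.

\medskip \noindent
More precisely, we keep only the hyperplanes that separate a given surface from the attracting points of the loxodromic elements of $G$. We call this set the \emph{hull} of $G$, and it suffices to prove that it is finite. In Section~\ref{section:Hull}, we show that the hull has finitely many orbits and that no hyperplane in it is skewered. If it is infinite, we deduce that infinitely many of its hyperplanes, in a single orbit, are in contact with one vertex. So the problem is one of local finiteness. These hyperplanes are points of a surface, and their Zariski closure is either the whole surface or contains an invariant curve. In both cases, we play ping-pong with a loxodromic element and produce an element that is not regularisable (Sections~\ref{section:Escape} and~\ref{section:Proofs}).

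\medskip \noindent
Several other ingredients have earlier sources. The pigeonhole argument of Section~\ref{section:Hull} is close to arguments used for almost automorphisms of trees \cite{LBW,GLU}. The dynamics of $\mathrm{PGL}_2$ on the projective line already plays a central role in \cite{LPU}. The canonical heights we use go back to Silverman \cite{Silverman} and Kawaguchi \cite{Kawaguchi}, and height inequalities for birational maps are derived from big divisors by Xie \cite{Xie}.

\section{Picard--Manin geometry}

\subsection{Generalities}

\noindent
We refer to \cite{Cantat,BC} for the material recalled in this subsection. A \emph{model} is a smooth projective surface $S$ endowed with a birational map to $\PP^2_k$. The group $\Bir(\PP^2_k)$ acts birationally on every model. An element is regularisable if and only if it is an automorphism of some model.

\medskip \noindent
The \emph{bubble space} $\BB(S)$ is the set of the points of $S$ and of the points infinitely near to them. We write $p \leq q$ if $q$ is equal or infinitely near to $p$, and we then call $p$ a \emph{predecessor} of $q$. The predecessors of a point form a finite chain, and the minimal elements of $\BB(S)$ are the points of $S$.

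\medskip \noindent
The \emph{Picard--Manin space} $\mathcal{Z}$ is the Hilbert completion of the direct limit of the N\'eron--Severi spaces $\NS(S)$ of all the models. It carries an intersection form of signature $(1,\infty)$. For every model $S$, there is an orthogonal decomposition
$$\mathcal{Z} = \NS(S) \oplus \ell^2(\BB(S)),$$
where the basis vector $e_p$ attached to $p \in \BB(S)$ is the class of the exceptional divisor of the blow-up of $p$. A class $\xi$ is \emph{determined on $S$} if it lies in $\NS(S)$, i.e.\ if $\xi \cdot e_p=0$ for every $p \in \BB(S)$. The group $\Bir(\PP^2_k)$ acts on $\mathcal{Z}$ by push-forward, through bounded operators that preserve the form. We will use the following standard facts.

\begin{itemize}
	\item[(P1)] A finite subset $A \subset \BB(S)$ closed under taking predecessors can be blown up. The resulting model has bubble space $\BB(S) \backslash A$, with the induced order and the same classes $e_p$. Since any two models have a common blow-up, their bubble spaces agree outside finite sets.
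	\item[(P2)] For $u \in \Bir(\PP^2_k)$, the set $\Base(u) \subset \BB(S)$ of its base-points on $S$ is finite and closed under taking predecessors. There is an isomorphism of ordered sets
	$$u_\bullet : \BB(S) \backslash \Base(u) \to \BB(S) \backslash \Base(u^{-1}) \quad \text{such that} \quad ue_p=e_{u_\bullet p}.$$
	If $p \in \Base(u)$ and if $H$ is an ample class on $S$, then $ue_p \cdot H>0$. In particular, $ue_p$ is then not of the form $e_q$ with $q \in \BB(S)$.
	\item[(P3)] If $u$ is defined at a point $x \in S$ and if $p \geq x$, then $p \notin \Base(u)$ and $u_\bullet p \geq u(x)$.
	\item[(P4)] If $\xi$ is a nef class on some model, then $\xi \cdot e_p \geq \xi \cdot e_q \geq 0$ for all $p \leq q$ in $\BB(S)$. Two non-zero nef classes that are not proportional have positive intersection.
\end{itemize}

\paragraph{Hyperplanes.} The vertices of the blow-up graph are the models, and the hyperplane containing the edge given by the blow-up of $p$ is determined by the class $e_p$. Thus $\BB(S)$ is the set of the hyperplanes one can cross from the vertex $S$ by blowing up, and the points of $S$ are those among them that are in contact with $S$. The relation $p<q$ means that $p$ separates $S$ from $q$. This dictionary guides our arguments, but the proofs do not depend on it.

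\subsection{Loxodromic transformations}

\noindent
The classes of square one in the positive cone of $\mathcal{Z}$ form a real hyperbolic space. An element $f \in \Bir(\PP^2_k)$ acts on it as an \emph{elliptic} isometry if $\deg(f^n)$ is bounded, as a \emph{loxodromic} isometry if $\lambda(f)>1$, and as a \emph{parabolic} isometry otherwise. From now on, these three words refer to this action.

\medskip \noindent
A loxodromic element $f$ has two isotropic eigenvectors $\theta_f^\pm$ in the closed positive cone, unique up to scaling, with $f \theta_f^\pm= \lambda(f)^{\pm 1} \theta_f^\pm$. We normalise them so that $\theta_f^+ \cdot \theta_f^-=1$. The form is negative definite on their orthogonal complement, so
\begin{equation}\label{eq:Limit}
\lambda(f)^{-n} f^n \underset{n \to + \infty}{\longrightarrow} \left( \xi \mapsto (\xi \cdot \theta_f^-) \, \theta_f^+ \right)
\end{equation}
in operator norm. If $f$ is an automorphism of a model $S$, then applying \eqref{eq:Limit} to an ample class shows that $\theta_f^\pm$ are nef classes determined on $S$. They are orthogonal to the canonical class $K_S$, because $K_S$ is fixed by $f$.

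\begin{lemma}\label{lem:Product}
Let $g,u \in \Bir(\PP^2_k)$ be two elements, with $g$ loxodromic and $u\theta_g^+ \cdot \theta_g^->0$. Then $g^Nu$ is loxodromic for every large $N$, and, up to scaling, $\theta^+_{g^Nu}$ converges to $\theta_g^+$ as $N \to + \infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:Limit}, the operators $\lambda(g)^{-N}g^Nu$ converge in norm to $\xi \mapsto (u\xi \cdot \theta_g^-)\theta_g^+$. This operator has rank one, and $u\theta_g^+ \cdot \theta_g^->0$ is a simple isolated eigenvalue of it, with eigenvector $\theta_g^+$. Such an eigenvalue and its eigenline vary continuously under small perturbations. So, for $N$ large, $g^Nu$ has a real eigenvalue $>1$ with an eigenvector close to $\theta_g^+$.
\end{proof}

\begin{lemma}\label{lem:NullCurves}
Let $g$ be a loxodromic automorphism of a model $S$. Only finitely many irreducible curves $C \subset S$ satisfy $\theta_g^+ \cdot C=0$, and their union is $g$-invariant.
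\end{lemma}

\begin{proof}
Invariance is clear. Set $\eta:= \theta_g^+ + \theta_g^-$, a nef class with $\eta^2>0$. Assume that $\theta_g^+ \cdot C=0$. The curves $g^{-n}(C)$, $n \geq 0$, have the same self-intersection, and
$$\eta \cdot g^{-n}(C)= \lambda(g)^{-n} \, \theta_g^- \cdot C$$
is bounded. By the Hodge index theorem, they represent only finitely many classes in the N\'eron--Severi lattice. Hence $\theta_g^- \cdot C=0$, and so $\eta \cdot C=0$. As $\eta$ is big, it is the sum of an ample class and of an effective $\mathbb{R}$-divisor, and $C$ has to be a component of the latter.
\end{proof}

\subsection{A regularisation criterion}

\noindent
The fixed vertices we are looking for will be provided by the following observation.

\begin{lemma}\label{lem:Criterion}
Let $G \leq \Bir(\PP^2_k)$ be a subgroup and $\Theta \subset \mathcal{Z}$ a non-empty $G$-invariant set of non-zero classes. Assume that there is a model on which all the classes of $\Theta$ are determined, nef, and orthogonal to the canonical class. Then $G$ is regularisable.
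\end{lemma}

\begin{proof}
Among the models on which all the classes of $\Theta$ are determined, choose one, say $S$, of minimal Picard number. By passing to a common blow-up, we see that these classes are nef on $S$ and orthogonal to $K_S$. We claim that every $u \in G$ is a morphism on $S$, which implies that $G \leq \Aut(S)$.

\medskip \noindent
Otherwise, let $\pi : Y \to S$ be the blow-up of $\Base(u)$ and let $\pi':= u \circ \pi$ be the resulting morphism. Let $F \subset Y$ be the exceptional curve of the last blow-up in $\pi$. Because this resolution is minimal, $C:= \pi'(F)$ is a curve. For every $\xi \in \Theta$, the class $u^{-1}\xi$ is determined on $S$, so
$$\xi \cdot C = \pi'^* \xi \cdot F = \pi^* (u^{-1} \xi) \cdot F=0.$$
Moreover, $K_S \cdot C \leq K_Y \cdot F=-1$. Thus $C$ is not proportional to $\xi$, and the Hodge index theorem gives $C^2<0$. By adjunction, $C$ is a $(-1)$-curve. All the classes of $\Theta$ are still determined on the model obtained by contracting $C$, which contradicts our choice of $S$.
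\end{proof}

\section{The hull of a subgroup}\label{section:Hull}

\noindent
In this section, $G \leq \Bir(\PP^2_k)$ is a finitely generated subgroup that contains a loxodromic element and all of whose elements are regularisable. Let $\Theta(G)$ denote the set of the positive multiples of the classes $\theta_f^+$, where $f \in G$ is loxodromic. This set is $G$-invariant, since $u\theta_f^+$ is a multiple of $\theta^+_{ufu^{-1}}$. Each of its classes is determined and nef on some model, which a priori depends on the class.

\begin{definition}
The \emph{hull} of $G$ over a model $S$ is
$$\Hull(S):= \{ p \in \BB(S) \mid \theta \cdot e_p>0 \text{ for some } \theta \in \Theta(G) \}.$$
Two points $p,q \in \BB(S)$ are \emph{equivalent} if $ue_p=e_q$ for some $u \in G$.
\end{definition}

\noindent
The hull is a union of equivalence classes, and it is closed under taking predecessors by (P4). According to (P2), the equality $ue_p=e_q$ means that $p \notin \Base(u)$ and $u_\bullet p=q$. If $p$ and $q$ are points of $S$, it implies that $u$ is defined at $p$ and that $u(p)=q$. Our goal is the next statement, whose proof will be completed in Section~\ref{section:Proofs}.

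\begin{thm}\label{thm:FiniteHull}
For every model $S$, the hull $\Hull(S)$ is finite.
\end{thm}

\noindent
Here, we reduce the theorem to a question of local finiteness.

\begin{prop}\label{prop:Reduction}
If the hull of $G$ is infinite over some model, then there exist a model $S$ and an infinite equivalence class $\kappa \subset \Hull(S)$ that consists of points of $S$.
\end{prop}

\noindent
We need two lemmas. The first one says that the hull has finitely many orbits of hyperplanes, and the second one that no hyperplane is skewered.

\begin{lemma}\label{lem:FinitelyMany}
For every model $S$, the hull $\Hull(S)$ is a union of finitely many equivalence classes.
\end{lemma}

\begin{proof}
Fix a finite symmetric generating set $A$ of $G$ and an ample class $H$ on $S$. Given $p \in \Hull(S)$, let $f \in G$ be a loxodromic element with $\theta_f^+ \cdot e_p>0$. By \eqref{eq:Limit}, we have $H \cdot f^{-n}e_p = f^nH \cdot e_p>0$ for some large $n$. So $f^{-n}e_p$ is not of the form $e_q$ with $q \in \BB(S)$. Write $f^{-n}=a_r \cdots a_1$ with $a_1, \ldots, a_r \in A$, and let $i$ be the first index such that $a_i \cdots a_1 e_p$ is not of this form. Then $a_{i-1} \cdots a_1 e_p=e_q$ for some $q \in \Base(a_i)$. Thus $p$ is equivalent to a point of the finite set $\bigcup_{a \in A} \Base(a)$.
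\end{proof}

\begin{lemma}\label{lem:NoSkewer}
If two points $p,q \in \BB(S)$ satisfy $p<q$, then they are not equivalent.
\end{lemma}

\begin{proof}
Assume that $ue_p=e_q$ for some $u \in G$. Since $p$ is not a base-point of $u$, no point $\geq p$ is. As $u_\bullet$ preserves the order, we can iterate it and get an infinite chain
$$p_0=p<p_1=q<p_2< \cdots \quad \text{with} \quad ue_{p_n}=e_{p_{n+1}}.$$
Let $X$ be a model of which $u$ is an automorphism. By (P1), for $n$ large, the points $p_n$ and $p_{n+1}$ belong to $\BB(X)$ and satisfy $p_n<p_{n+1}$ there. This is impossible, since an automorphism of $X$ preserves the number of predecessors in $\BB(X)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Reduction}.]
Let $S_0$ be a model such that $\Hull(S_0)$ is infinite. Given two equivalence classes $\kappa,\kappa' \subset \Hull(S_0)$, write $\kappa \prec \kappa'$ if there exist $p \in \kappa$ and $p' \in \kappa'$ with $p<p'$.

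\begin{claim}\label{claim:Every}
If $\kappa \prec \kappa'$, then every point of $\kappa$ is a strict predecessor of some point of $\kappa'$.
\end{claim}

\noindent
Indeed, let $p<p'$ be as above and let $q \in \kappa$, say $ue_p=e_q$ with $u \in G$. Neither $p$ nor $p'$ is a base-point of $u$, and $u_\bullet p'$ is a point of $\kappa'$ satisfying $q<u_\bullet p'$. This proves the claim.

\medskip \noindent
It follows that $\prec$ is transitive, and it is irreflexive by Lemma~\ref{lem:NoSkewer}. Since a point has finitely many predecessors, Claim~\ref{claim:Every} also shows that $\kappa'$ is infinite whenever $\kappa$ is infinite and $\kappa \prec \kappa'$. Therefore, the union of the finite classes of $\Hull(S_0)$ is closed under taking predecessors. This union is finite by Lemma~\ref{lem:FinitelyMany}, so we can blow it up. Let $S$ be the resulting model.

\medskip \noindent
The hull $\Hull(S)$ is the union of the infinite classes of $\Hull(S_0)$. There are finitely many of them and at least one, so we can choose a class $\kappa$ that is $\prec$-minimal among them. A point of $\kappa$ has no strict predecessor in $\Hull(S)$, and hence none in $\BB(S)$. In other words, it is a point of $S$.
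\end{proof}

\noindent
We conclude this section by noticing that any loxodromic element can be used to detect a given point of the hull.

\begin{lemma}\label{lem:Detect}
Let $G_0 \leq G$ be a finite-index subgroup, $g \in G$ a loxodromic element, and $p \in \Hull(S)$ a point. Up to replacing $g$ with $g^{-1}$, there exists a loxodromic element $f \in G_0$ such that $f^n \theta_g^+ \cdot e_p>0$ for every large $n$.
\end{lemma}

\begin{proof}
Let $f \in G$ be a loxodromic element with $\theta_f^+ \cdot e_p>0$. Up to taking a positive power, it belongs to $G_0$. At least one of $\theta_g^+$ and $\theta_g^-$ is not proportional to $\theta_f^-$. So, up to inverting $g$, we have $\theta_g^+ \cdot \theta_f^->0$, and the conclusion follows from \eqref{eq:Limit}.
\end{proof}

\section{Escaping orbits}\label{section:Escape}

\noindent
Given a birational self-map $w$ of a model $S$, we say that the forward orbit of a point $x \in S$ is \emph{well defined} if $w$ is defined at $x$, at $w(x)$, at $w(w(x))$, and so on. In this section, we first explain how such orbits prevent a transformation from being regularisable, and then we give two ways to produce them.

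\subsection{An obstruction}

\begin{prop}\label{prop:Obstruction}
Let $g$ be a loxodromic automorphism of a model $S$, let $u \in \Bir(\PP^2_k)$, and let $p \in S$ be a point with $u\theta_g^+ \cdot e_p>0$. Then $u\theta_g^+ \cdot \theta_g^->0$. Assume in addition that, for every large $N$, the forward orbit of $g^N(p)$ under $g^Nu$ is well defined. Then $g^Nu$ is not regularisable for $N$ large.
\end{prop}

\begin{proof}
The class $\theta_g^-$ is determined on $S$ but $u\theta_g^+$ is not. So these two nef classes are not proportional, hence $u\theta_g^+ \cdot \theta_g^->0$. By Lemma~\ref{lem:Product}, for $N$ large, $w:=g^Nu$ is loxodromic and $u\theta_w^+ \cdot e_p>0$. Setting $p_0:=g^N(p)$, we get
$$\lambda(w) \, \theta_w^+ \cdot e_{p_0} = g^Nu \theta_w^+ \cdot g^N e_p = u\theta_w^+ \cdot e_p>0.$$
Because the forward orbit of $p_0$ is well defined, (P3) allows us to define $p_{n+1}:= w_\bullet p_n$ for every $n \geq 0$. Indeed, by induction, $p_n$ is equal or infinitely near to the $n$th point of this orbit. Now,
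$$\theta_w^+ \cdot e_{p_n} = \theta_w^+ \cdot w^n e_{p_0} = \lambda(w)^{-n} \, \theta_w^+ \cdot e_{p_0}.$$
These numbers are positive and pairwise distinct. So $\theta_w^+ \cdot e_q \neq 0$ for infinitely many $q \in \BB(S)$, and it follows from (P1) that $\theta_w^+$ is not determined on any model. Therefore, $w$ is not an automorphism of any model.
\end{proof}

\subsection{Ping-pong with heights}

\noindent
Our first source of well-defined orbits is arithmetic.

\begin{prop}\label{prop:Heights}
Let $g$ be a loxodromic automorphism of a model $S$, with $S$ and $g$ defined over a finitely generated subfield $K \subset k$. There exists a proper closed subset $W \subset S$ with the following property. Let $p \in S(K) \backslash W$, and let $u$ be a birational self-map of $S$, defined over $K$, such that $u\theta_g^+ \cdot \theta_g^->0$. Then the forward orbit of $g^N(p)$ under $g^Nu$ is well defined for every large $N$.
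\end{prop}

\noindent
We use the height machine over an infinite finitely generated field $K$. It associates to every projective variety $Y$ over $\overline{K}$ and to every $D \in \mathrm{Pic}(Y) \otimes \mathbb{R}$ a function $h_D : Y(\overline{K}) \to \mathbb{R}$, well defined up to a bounded function, in such a way that:
\begin{itemize}
	\item $h_D$ depends linearly on $D$ and is compatible with pull-backs by morphisms;
	\item $h_D$ is bounded below if $D$ is ample, and it is bounded below outside the support of $D$ if $D$ is an effective $\mathbb{R}$-divisor;
	\item (Northcott property) if $Y$ is defined over $K$ and if $D$ is ample, then $\{ x \in Y(K) \mid h_D(x) \leq B \}$ is finite for every $B$.
\end{itemize}
For number fields, and for function fields of varieties over finite fields, see \cite[Chapters~3 and~4]{Lang}. For the other fields of characteristic zero, see \cite{Moriwaki}.

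\begin{proof}[Proof of Proposition~\ref{prop:Heights}.]
If $K$ is finite, take $W:=S(K)$. So we assume that $K$ is infinite. The statement only involves $K$-points and intersection numbers, so we may also assume that $k= \overline{K}$. Write $\lambda$ and $\theta^\pm$ for $\lambda(g)$ and $\theta_g^\pm$. Since $S$ is rational, $\NS(S)= \mathrm{Pic}(S) \otimes \mathbb{R}$.

\medskip \noindent
Fix an ample divisor $H$ on $S$ and an associated height $h \geq 1$. We have $g^* \theta^-= \lambda \theta^-$ and $(g^{-1})^* \theta^+= \lambda \theta^+$. By Tate's limit argument \cite{CS}, the classes $\theta^\pm$ admit height functions $h^\pm$ such that
$$h^+ \circ g= \lambda^{-1} h^+ \quad \text{and} \quad h^- \circ g = \lambda h^-.$$
Because $H$ is ample, there is a constant $c>0$ such that $|h^\pm| \leq c h$. Let $Z$ be the union of the irreducible curves orthogonal to $\theta^+$. It is a $g$-invariant proper closed subset by Lemma~\ref{lem:NullCurves}. For every $\varepsilon>0$, set
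$$U_\varepsilon:= \left\{ x \in S(K) \backslash Z \mid h(x) \geq 1/\varepsilon \text{ and } h^+(x) \leq \varepsilon h(x) \right\}.$$
These sets decrease as $\varepsilon \to 0$. They will play the role of small neighbourhoods of an attracting point of $g$.

\begin{claim}\label{claim:Avoid}
Every proper closed subset of $S$ is disjoint from $U_\varepsilon$ for $\varepsilon$ small enough.
\end{claim}

\noindent
It suffices to consider irreducible subsets. The claim is clear for a point and for a component of $Z$. If $C$ is any other irreducible curve, then $\theta^+ \cdot C>0$, so the restriction of $\theta^+- \delta H$ to $C$ is ample for some $\delta>0$. Hence $h^+ \geq \delta h-B$ on $C$ for some constant $B$. For $\varepsilon<\delta$, a point of $C \cap U_\varepsilon$ would give $(\delta- \varepsilon)/\varepsilon \leq B$, which fails when $\varepsilon$ is small. Claim~\ref{claim:Avoid} is proved.

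\begin{claim}\label{claim:Transverse}
Let $u$ be a birational self-map of $S$, defined over $K$, such that $u\theta^+ \cdot \theta^->0$. There exist $\varepsilon,\delta>0$ such that, for every $x \in U_\varepsilon$, the map $u$ is defined at $x$, the point $u(x)$ does not belong to $Z$, and
$$h^-(u(x)) \geq \delta h(x), \qquad h(u(x)) \leq h(x)/\delta.$$
\end{claim}

\noindent
Let $\pi,\pi' : Y \to S$ be birational morphisms with $\pi'=u \circ \pi$. The class $\pi'^*\theta^- + \pi^* \theta^+$ is nef and has square $2 \, u\theta^+ \cdot \theta^->0$, so it is big. The class $\pi^*H$ is big as well. Consequently, for $\delta>0$ small enough, the two classes
$$\pi'^*\theta^- + \pi^* \theta^+ - 3 \delta \, \pi^*H \quad \text{and} \quad \pi^*H- 2 \delta \, \pi'^*H$$
are represented by effective $\mathbb{R}$-divisors. So there exist a constant $B$ and a proper closed subset $V \subset S$, containing the indeterminacy points of $u$, such that
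$$h^-(u(x))+h^+(x) \geq 3 \delta h(x)-B \quad \text{and} \quad h(x) \geq 2 \delta h(u(x))-B$$
for every $x \notin V$. Up to enlarging $V$, we also have $u(x) \notin Z$ for every $x \notin V$. By Claim~\ref{claim:Avoid}, we can choose $\varepsilon \leq \delta$ so small that $U_\varepsilon$ avoids $V$ and that $B \leq \min(\delta,1)/\varepsilon$. For $x \in U_\varepsilon$, we then have $h^+(x) \leq \delta h(x)$ and $B \leq \min(\delta,1) h(x)$. The two inequalities of Claim~\ref{claim:Transverse} follow.

\medskip \noindent
We can now define $W$. A $g$-periodic point $x$ satisfies $h^+(x)=h^-(x)=0$. On the other hand, Claim~\ref{claim:Transverse} applied to the identity shows that $h^-$ is positive on some $U_{\varepsilon_0}$. So the periodic points of $S(K) \backslash Z$ satisfy $h<1/\varepsilon_0$, and there are finitely many of them. Let $W$ be the union of $Z$ and of these points.

\medskip \noindent
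Let $p$ and $u$ be as in the proposition, and let $\varepsilon,\delta$ be given by Claim~\ref{claim:Transverse}. The points $g^N(p)$ are pairwise distinct and lie in $S(K) \backslash Z$. So $h(g^N(p))$ tends to infinity by the Northcott property, while $h^+(g^N(p))$ tends to zero. Thus $g^N(p) \in U_\varepsilon$ for every large $N$.

\medskip \noindent
Finally, let $x \in U_\varepsilon$ and set $z:=g^N(u(x))$. This is a point of $S(K) \backslash Z$ satisfying
$$h(z) \geq \frac{h^-(z)}{c} \geq \frac{\lambda^N \delta}{c} h(x) \quad \text{and} \quad h^+(z) = \lambda^{-N} h^+(u(x)) \leq \frac{c}{\lambda^N \delta} h(x).$$
As soon as $\lambda^N \delta/c \geq \max(1,1/\varepsilon)$, we get $h(z) \geq h(x) \geq 1/\varepsilon$ and $h^+(z) \leq \varepsilon h(z)$, i.e.\ $z \in U_\varepsilon$. Thus, for every large $N$, the map $g^Nu$ is defined on $U_\varepsilon$ and sends $U_\varepsilon$ into itself. Since $g^N(p) \in U_\varepsilon$, its forward orbit is well defined.
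\end{proof}

\subsection{Ping-pong on curves}

\noindent
Proposition~\ref{prop:Heights} says nothing about the points of an invariant curve. For these, we use the dynamics on the curve itself.

\begin{prop}\label{prop:Curves}
Let $C$ be a smooth projective curve, $\gamma,\varphi \in \Aut(C)$ two automorphisms, and $p \in C$ a point with infinite $\gamma$-orbit. If $C= \PP^1$ and $\gamma$ is not diagonalisable, assume that $\varphi$ is not a diagonalisable automorphism of infinite order. Then infinitely many integers $n \geq 1$ have the following property. For every finite set $F \subset C$ and every large $N$, the forward orbit of $\gamma^N(p)$ under $\gamma^N \varphi^n$ avoids $F$.
\end{prop}

\begin{proof}
Since $\gamma$ has infinite order, $C$ has genus at most one. We distinguish three cases.

\medskip \noindent
\emph{Case 1: $C$ has genus one.} Fix an origin. An automorphism that is not a translation has a fixed point, and hence finite order. So $\gamma$ is the translation by a point $a$ of infinite order. Take any $n$ such that $\varphi^n$ is a translation, say by $b$. The orbit under consideration consists of the points $p+Na+j(Na+b)$, $j \geq 0$. Because $\mathbb{Q}$ is divisible, there is a homomorphism $\chi : C(k) \to \mathbb{Q}$ with $\chi(a)=1$. For $N \geq - \chi(b)$, we have $\chi \geq \chi(p)+N$ on the orbit. So the orbit avoids $F$ for $N$ large.

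\medskip \noindent
\emph{Case 2: $C= \PP^1$ and $\gamma$ is diagonalisable.} In a suitable coordinate, $\gamma(z)= \alpha z$ where $\alpha$ is not a root of unity, and $p \notin \{0, \infty\}$. Let $L \subset k$ be a finitely generated field containing $\alpha$, $p$, and the coefficients of $\varphi$. By \cite[Lemma~4.1]{Tits}, it admits an absolute value with $|\alpha| \neq 1$. Up to replacing $z$ with $1/z$, we have $|\alpha|>1$. The equality $\varphi^n(\infty)=0$ cannot hold for two consecutive values of $n$. Take any $n$ such that $\varphi^n(\infty) \neq 0$. For $R$ large, the set $U:= \{ z \in L \mid |z|>R \}$ avoids $F$ and the pole of $\varphi^n$, and $|\varphi^n|$ is bounded below on $U$ by a positive constant. For $N$ large, we then have $\gamma^N(p) \in U$ and $\gamma^N \varphi^n(U) \subset U$.

\medskip \noindent
\emph{Case 3: $C= \PP^1$ and $\gamma$ is not diagonalisable.} Then $k$ has characteristic zero and, in a suitable coordinate, $\gamma(z)=z+1$ and $p \neq \infty$. By assumption, $\varphi^n$ is trivial or unipotent for infinitely many $n$. Take such an $n$. If $\varphi^n(\infty)= \infty$, then $\varphi^n$ is a translation and we argue as in Case~1, with the additive group $k$ in place of $C(k)$. Otherwise, let $L \subset k$ be a finitely generated field containing $p$ and the coefficients of $\varphi$, and embed it in $\mathbb{C}$. For $R$ large, the set $U:= \{ z \in L \mid |z|>R\}$ avoids $F$, and $\varphi^n(U)$ is a bounded subset of $\mathbb{C}$. For $N$ large, we again have $\gamma^N(p) \in U$ and $\gamma^N \varphi^n(U) \subset U$.
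\end{proof}

\section{Regularisation}\label{section:Proofs}

\subsection{Finiteness of the hull}

\noindent
We now combine the results of the two previous sections. The group $G$ is as in Section~\ref{section:Hull}.

\begin{proof}[Proof of Theorem~\ref{thm:FiniteHull}.]
Assume for contradiction that the hull is infinite over some model. Let $S$ and $\kappa \subset \Hull(S) \cap S$ be given by Proposition~\ref{prop:Reduction}, and let $\overline{\kappa}$ be the Zariski closure of $\kappa$ in $S$. We are going to find an element of $G$ that is not regularisable.

\medskip \noindent
\emph{Case 1: $\overline{\kappa}=S$.} Fix a loxodromic element $g \in G$ and a model $X$ of which it is an automorphism. Let $K \subset k$ be a finitely generated field over which $S$, $X$, the birational map $S \dashrightarrow X$, a finite generating set of $G$, and one point $x_0 \in \kappa$ are defined. Every point of $\kappa$ can be written as $u(x_0)$ for some $u \in G$ defined at $x_0$, so $\kappa \subset S(K)$. The map $S \dashrightarrow X$ is an isomorphism between dense open subsets. Therefore, $\Hull(X) \cap X(K)$ is Zariski dense in $X$.

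\medskip \noindent
Choose a point $p$ in this set outside the two closed subsets that Proposition~\ref{prop:Heights} associates to $g$ and to $g^{-1}$. By Lemma~\ref{lem:Detect}, up to inverting $g$, there exists $u \in G$ with $u\theta_g^+ \cdot e_p>0$. The first assertion of Proposition~\ref{prop:Obstruction} gives $u\theta_g^+ \cdot \theta_g^->0$. By Proposition~\ref{prop:Heights}, the forward orbit of $g^N(p)$ under $g^Nu$ is well defined for every large $N$. So Proposition~\ref{prop:Obstruction} shows that $g^Nu$ is not regularisable for $N$ large, a contradiction.

\medskip \noindent
\emph{Case 2: $\overline{\kappa} \neq S$.} Because $\kappa$ is infinite, $\overline{\kappa}$ has a component $E$ of dimension one. Let $C$ denote the normalisation of $E$.

\begin{claim}\label{claim:Invariant}
Some finite-index subgroup $G_0 \leq G$ maps $E$ birationally to itself, and the induced homomorphism $G_0 \to \Aut(C)$, $u \mapsto \bar{u}$, has infinite image.
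\end{claim}

\noindent
Let $E'$ be a one-dimensional component of $\overline{\kappa}$ and let $u \in G$. The set $\kappa \cap E'$ is infinite, and $u$ is defined at all but finitely many of its points. For such a point $x$, the point $u_\bullet x$ belongs to $\kappa$. So it is a point of $S$, and it equals $u(x)$ by (P3). As $u_\bullet$ is injective, $u$ does not contract $E'$, and the image of $E'$ contains infinitely many points of $\kappa$. Thus $G$ permutes the one-dimensional components of $\overline{\kappa}$. Let $G_0$ be the stabiliser of $E$.

\medskip \noindent
The classes $e_x$, $x \in \kappa$, lie in a single $G$-orbit, and so in finitely many $G_0$-orbits. Hence there are infinitely many smooth points $x$ of $E$ whose classes $e_x$ lie in the same $G_0$-orbit. These points lie in a single orbit for the action of $G_0$ on $C$. Claim~\ref{claim:Invariant} is proved.

\begin{claim}\label{claim:InfiniteOrder}
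There exists a loxodromic element $g \in G_0$ such that $\bar{g}$ has infinite order.
\end{claim}

\noindent
The group $\Aut(C)$ is finite, virtually abelian, or linear, so its finitely generated torsion subgroups are finite. Since $G_0$ is finitely generated, there exists $t \in G_0$ such that $\bar{t}$ has infinite order. Let $g_0 \in G_0$ be loxodromic. If $\bar{g}_0$ has infinite order, we are done. Otherwise, up to taking a power, $\bar{g}_0$ is trivial. The elements $t$ and $t^2$ cannot both send $\theta_{g_0}^+$ to a multiple of $\theta_{g_0}^-$, since $t$ would then map the two distinct lines $\mathbb{R}\theta_{g_0}^\pm$ to the same line. So, by Lemma~\ref{lem:Product}, $g:=g_0^Nt^i$ is loxodromic for some $i \in \{1,2\}$ and some large $N$. As $\bar{g}= \bar{t}^i$, Claim~\ref{claim:InfiniteOrder} is proved.

\medskip \noindent
Fix such an element $g$. If $C= \PP^1$, we choose it so that $\bar{g}$ is diagonalisable whenever this is possible. Let $X$ be a model of which $g$ is an automorphism. The divisorial valuation defined by $E$ is $g$-invariant. If its centre on $X$ is a point, this point is fixed by $g$, and $g$ lifts to an automorphism of its blow-up. After finitely many such blow-ups the centre becomes a curve. So we may assume that $E$ corresponds to a curve $E_X \subset X$, whose normalisation is again $C$.

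\medskip \noindent
The map $S \dashrightarrow X$ is an isomorphism at the generic point of $E$, so $\Hull(X)$ contains infinitely many points of $E_X$. An automorphism of $C$ of infinite order has at most two periodic points. Therefore, we can choose a smooth point $p$ of $E_X$ that belongs to $\Hull(X)$ and has infinite $\bar{g}$-orbit. By Lemma~\ref{lem:Detect}, up to inverting $g$, there exists a loxodromic element $f \in G_0$ such that $f^n \theta_g^+ \cdot e_p>0$ for every large $n$.

\medskip \noindent
Our choice of $g$ ensures that Proposition~\ref{prop:Curves} applies to $\gamma:= \bar{g}$ and $\varphi:= \bar{f}$. Fix a large integer $n$ given by this proposition and set $u:=f^n$. Let $F \subset C$ be the finite set of the points lying over the indeterminacy points of $u$ on $X$. For every large $N$, the forward orbit of $\bar{g}^N(p)$ under $\bar{g}^N \bar{u}$ avoids $F$. Its image in $E_X$ is the forward orbit of $g^N(p)$ under $g^Nu$, which is therefore well defined. By Proposition~\ref{prop:Obstruction}, $g^Nu$ is not regularisable for $N$ large. This is again a contradiction.
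\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem~\ref{thm:Main}.]
First, assume that $G$ contains a loxodromic element. By Theorem~\ref{thm:FiniteHull}, the hull $\Hull(\PP^2_k)$ is finite. It is closed under taking predecessors, so we can blow it up and get a model $S$ with $\Hull(S)= \emptyset$. By (P4), every class of $\Theta(G)$ is determined on $S$. Such a class is nef and orthogonal to the canonical class on a model regularising the corresponding element of $G$. Passing to a common blow-up shows that the same holds on $S$. So $G$ is regularisable by Lemma~\ref{lem:Criterion}.

\medskip \noindent
Next, assume that $G$ contains a parabolic element $g$ but no loxodromic element. Let $S$ be a model of which $g$ is an automorphism, and let $H$ be an ample class on $S$. The degrees $g^nH \cdot H$ tend to infinity, and the classes $g^nH/(g^nH \cdot H)$ converge to a non-zero nef class $\xi \in \NS(S)$ that represents the fixed point of $g$ at infinity. Since $K_S \cdot g^nH$ does not depend on $n$, we have $K_S \cdot \xi=0$. A group of isometries of a hyperbolic space that contains no loxodromic element fixes the fixed point at infinity of each of its parabolic elements; see \cite[Section~8]{Gromov} or \cite[Section~6]{Cantat}. So the ray $\mathbb{R}_{>0} \xi$ is $G$-invariant, and Lemma~\ref{lem:Criterion} applies again.

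\medskip \noindent
Finally, assume that all the elements of $G$ are elliptic. The main theorem of \cite{LPU} states that the degree is bounded on such a finitely generated group. A transformation of degree $d$ has at most $3(d-1)$ base-points, so $b$ is bounded on $G$. By the criterion of \cite{LU} recalled in the introduction, $G$ is regularisable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Median}.]
If $\mu$ vanishes on $G$, then every element of $G$ is regularisable \cite{BD,LU}. By Theorem~\ref{thm:Main}, $G$ is a group of automorphisms of some model, and so it fixes the corresponding vertex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Salem}.]
If $\lambda(f)=1$, then $\deg(f^n)$ is bounded, or grows linearly, or grows quadratically, and $f$ is regularisable in the first and third cases \cite{DF,BC}. If $\lambda(f)$ is a Salem number, then $f$ is regularisable by \cite[Theorem~A]{BC}. So Theorem~\ref{thm:Main} applies.
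\end{proof}

\begin{remark}\label{rem:Perfect}
Theorem~\ref{thm:Main} also holds over a perfect field $k$, with surfaces and conjugations defined over $k$. Indeed, if the elements of $G$ are regularisable over $k$, then they are regularisable over $\overline{k}$, and hence so is $G$. The number of base-points is then bounded on $G$. The criterion of \cite{LU}, applied over $k$, shows that $G$ is regularisable over $k$.
\end{remark}

\addcontentsline{toc}{section}{References}

{\footnotesize
\begin{thebibliography}{LBW19}

\bibitem[BC16]{BC} J.~Blanc and S.~Cantat. Dynamical degrees of birational transformations of projective surfaces. \emph{J. Amer. Math. Soc.}, 29:415--471, 2016.

\bibitem[BD15]{BD} J.~Blanc and J.~D\'eserti. Degree growth of birational maps of the plane. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 14:507--533, 2015.

\bibitem[Can11]{Cantat} S.~Cantat. Sur les groupes de transformations birationnelles des surfaces. \emph{Ann. of Math. (2)}, 174:299--340, 2011.

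\bibitem[CS93]{CS} G.~Call and J.~Silverman. Canonical heights on varieties with morphisms. \emph{Compositio Math.}, 89:163--205, 1993.

\bibitem[DF01]{DF} J.~Diller and C.~Favre. Dynamics of bimeromorphic maps of surfaces. \emph{Amer. J. Math.}, 123:1135--1169, 2001.

\bibitem[Fav10]{Favre} C.~Favre. Le groupe de Cremona et ses sous-groupes de type fini. S\'eminaire Bourbaki, \emph{Ast\'erisque}, 332, 2010.

\bibitem[Gen22]{Genevois} A.~Genevois. Translation lengths in crossing and contact graphs of quasi-median graphs. arXiv:2209.06441, 2022.

\bibitem[GLU24]{GLU} A.~Genevois, A.~Lonjou, and C.~Urech. Cremona groups over finite fields, Neretin groups, and non-positively curved cube complexes. \emph{Int. Math. Res. Not.}, 2024.

\bibitem[Gro87]{Gromov} M.~Gromov. Hyperbolic groups. In \emph{Essays in group theory}, pages 75--263. Springer, 1987.

\bibitem[Kaw08]{Kawaguchi} S.~Kawaguchi. Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint. \emph{Amer. J. Math.}, 130:159--186, 2008.

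\bibitem[Lan83]{Lang} S.~Lang. \emph{Fundamentals of Diophantine geometry}. Springer, 1983.

\bibitem[LBW19]{LBW} A.~Le~Boudec and P.~Wesolek. Commensurated subgroups in tree almost automorphism groups. \emph{Groups Geom. Dyn.}, 13:1--30, 2019.

\bibitem[Lon25]{Survey} A.~Lonjou. Survey on Cremona groups from a median geometric point of view. arXiv:2510.10838, 2025.

\bibitem[LPU24]{LPU} A.~Lonjou, P.~Przytycki, and C.~Urech. Finitely generated subgroups of algebraic elements of plane Cremona groups are bounded. \emph{J. \'Ec. polytech. Math.}, 11, 2024.

\bibitem[LU21]{LU} A.~Lonjou and C.~Urech. Actions of Cremona groups on CAT(0) cube complexes. \emph{Duke Math. J.}, 170:3703--3743, 2021.

\bibitem[Mor00]{Moriwaki} A.~Moriwaki. Arithmetic height functions over finitely generated fields. \emph{Invent. Math.}, 140:101--142, 2000.

\bibitem[Osa18]{Osajda} D.~Osajda. Group cubization. \emph{Duke Math. J.}, 167:1049--1055, 2018.

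\bibitem[Sag95]{Sageev} M.~Sageev. Ends of group pairs and non-positively curved cube complexes. \emph{Proc. London Math. Soc. (3)}, 71:585--617, 1995.

\bibitem[Sil91]{Silverman} J.~Silverman. Rational points on K3 surfaces: a new canonical height. \emph{Invent. Math.}, 105:347--373, 1991.

\bibitem[Tit72]{Tits} J.~Tits. Free subgroups in linear groups. \emph{J. Algebra}, 20:250--270, 1972.

\bibitem[Xie24]{Xie} J.~Xie. Algebraic dynamics and recursive inequalities. Preprint, 2024.

\end{thebibliography}
}

\end{document}
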